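# Every simple drawing of a complete graph has a plane Hamiltonian cycle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Rafla's 1988 conjecture that every simple drawing of $K_n$, $n\ge3$, contains a crossing-free Hamiltonian cycle. We also prove two conjectured strengthenings: the cycle can be chosen inside a crossing-free subgraph with $2n-3$ edges, and any two vertices are joined by a crossing-free Hamiltonian path. The proof shows that the 2-connected plane extensions of any plane subgraph form an acyclic poset. A degree argument then produces a flow with plane support, which we round to a Hamiltonian cycle.

## 1. Introduction

A drawing of a graph is *simple* if any two edges have at most one common point, which is a common endpoint or a proper crossing. A subgraph is *plane* if no two of its edges cross.

Rafla [14] conjectured that every simple drawing of $K_n$, $n\ge 3$, has a plane Hamiltonian cycle. Aichholzer, Orthaber and Vogtenhuber [2] conjectured that any two vertices are the ends of a plane Hamiltonian path. Bergold, Felsner, Reddy and Scheucher [6] conjectured that there is always a plane Hamiltonian subgraph with $2n-3$ edges.

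**Previous results.** Rafla's conjecture was known for $n\le10$ [6] and for special classes, including cylindrical and strongly c-monotone drawings [2], convex drawings [5] and separable drawings [3]. For arbitrary simple drawings, the best bounds we know of were the following.

* There is a plane path of length $\Omega(\log n/\log\log n)$. This is due to Aichholzer, García, Tejel, Vogtenhuber and Weinberger [1] and, independently, Suk and Zeng [16]. The same bound holds for cycles [1]. Suk and Zeng conjectured a bound $n^{\varepsilon}$ for paths.
* There are $\Omega(\sqrt n)$ pairwise disjoint edges [1].

We prove all three conjectures on Hamiltonicity.

**Theorem 1.** *Let $D$ be a simple drawing of $K_n$, $n\ge3$.*

1. *$D$ has a plane subgraph with at least $2n-3$ edges that contains a Hamiltonian cycle.*
2. *For any distinct vertices $t,u$, $D$ has a plane subgraph with at least $2n-3$ edges that contains a Hamiltonian path from $t$ to $u$.*

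The number $2n-3$ is best possible, by points in convex position. Theorem 1 implies the conjecture of Suk and Zeng. It also gives $\lfloor n/2\rfloor$ pairwise disjoint edges, which is optimal.

**Method.** Our starting point is the augmentation idea of Fulek [9]. Using a lemma of Ruiz-Vargas (see [10]), he extends a plane subgraph until its minimum degree is two, and then looks for the desired structure with the help of this extension. García, Pilz and Tejel strengthened the augmentation step as follows. This is the only result on simple drawings that we import.

**Theorem A** ([11]). *In a simple drawing of $K_n$, $n\ge3$, every maximal plane subgraph is spanning and 2-connected.*

A single 2-connected extension need not contain a long path, as $K_{2,n-2}$ shows. We therefore consider all extensions at once. Section 3 shows that they form an acyclic space. Section 4 assigns a flow to each point of such a space and finds a point where every vertex carries one unit. Section 5 rounds that flow. The passage from acyclicity to existence is in the spirit of Sperner's lemma and its use by Aharoni and Haxell [4].

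## 2. Preliminaries

We draw on the sphere. Without changing which edges cross, we may assume that edges are piecewise linear and that no three pass through one crossing. A 2-connected graph has at least three vertices.

A face of a connected plane graph with at least one edge is an open disc. We regard it as a polygon whose *corners* are the occurrences of vertices in its boundary walk. One vertex may have several corners in a face. A connected plane graph on at least three vertices is 2-connected exactly when this never happens. A *chord* of a face is an edge of $D$ whose interior lies in that face. For an open region $R$, let $X(R)$ be the simplicial complex of noncrossing sets of edges of $D$ whose interiors lie in $R$.

A complex is *acyclic* if its augmented integral chain complex is exact. In particular, an acyclic complex has a vertex. Posets are identified with their order complexes. We use these standard facts [7, 8, 13].

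* A join with an acyclic complex is acyclic. So is the union of two acyclic complexes with acyclic intersection.
* If a nonempty simplex has acyclic link, deleting all simplices that contain it does not change homology.
* *Quillen's fibre lemma.* An order-preserving map $g:P\to Q$ of finite posets induces an isomorphism in homology if every $g^{-1}(Q_{\ge q})$ is acyclic.
* *Carrier lemmas.* Assign subspaces of a target space monotonically to the simplices of a complex. If they are contractible, some continuous map sends each simplex into its assigned subspace. If they are acyclic, there is an augmentation-preserving chain map carried by them, and any two such maps are chain homotopic.

We also need a familiar link argument.

**Lemma 2.** *Partition the vertices of a finite complex $X$ as $T\sqcup T'$. For each simplex $\tau\subseteq T'$, including the empty one, put $X_\tau=\{Y\subseteq T:Y\cup\tau\in X\}$. If $X_\tau$ is acyclic for all $\tau\neq\emptyset$, then $X$ and $X_\emptyset$ have the same homology.*

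*Proof.* Process the nonempty simplices $\tau\subseteq T'$ in order of decreasing size, each time deleting all simplices containing $\tau$. When $\tau$ is processed, its link is $X_\tau$. ∎

## 3. The space of plane extensions

Let $F$ be a spanning plane subgraph of $D$, possibly with isolated vertices. Let $L(F)$ be the complex of sets $A$ of edges not in $F$ such that $F\cup A$ is plane. It is the join of the complexes $X(\Phi)$ over the faces $\Phi$ of $F$. Let $\mathcal Q(F)$ be the poset of spanning 2-connected plane subgraphs containing $F$, ordered by inclusion.

**Theorem 3.** *Let $D$ be a simple drawing of $K_n$, $n\ge3$, and let $F$ be a spanning plane subgraph.*

*(a) If $F$ is not 2-connected, then $L(F)$ is acyclic.*

*(b) $\mathcal Q(F)$ is acyclic.*

For a fixed drawing, (a) for all $F$ implies (b) for all $F$. Indeed, the poset of all plane supergraphs of $F$ has a least element, so it is acyclic. Delete its non-2-connected members $G$ in order of increasing size. When $G$ is deleted, the elements above it form the face poset of $L(G)$. Thus the link of $G$ is acyclic, and homology is unchanged.

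We prove (a) by induction on $n$. For $n=3$, $L(F)$ is a nonempty simplex. The induction step needs two lemmas.

### 3.1. Two planar lemmas

**Lemma 4.** *Let $\Psi$ be a face of a connected plane graph $H$. Let two corners, at distinct vertices $a,b$, divide its boundary into walks $P$ and $P^*$ from $a$ to $b$. Suppose that $P$ traverses every edge of $H$. Then every 2-connected plane graph $G\supseteq H$ with $V(G)=V(H)$ contains a chord of $\Psi$ joining two corners of $P$. The two end corners count as corners of $P$.*

*Proof.* Each edge of $P^*$ occurs twice on the boundary of $\Psi$, once in each walk, and so is a bridge. Hence $P^*$ is a path $r_0r_1\dots r_\ell$, and $P$ traverses its edges once each, in order.

Let $x_0,\dots,x_m$ be the corners of $P$. Let $h(i)$ be the number of edges of $P^*$ that $P$ has traversed on reaching $x_i$. Then $h(0)=0$ and $h(m)=\ell$. The subwalk from $x_i$ to $x_{i'}$ visits every vertex $r_j$ with $h(i)<j\le h(i')$.

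Suppose that $G$ has no chord as claimed. Let $0=i_0<i_1<\dots<i_s=m$, where $x_{i_1},\dots,x_{i_{s-1}}$ are the interior corners of $P$ at which chords of $G$ end. All these chords lead to interior corners of $P^*$. The subwalk from $x_{i_{q-1}}$ to $x_{i_q}$ lies on a single face $\Psi_q\subseteq\Psi$ of $G$. Let $J_q$ be the set of $j$ with $0<j<\ell$ for which the corner $r_j$ of $P^*$ belongs to $\Psi_q$.

The set $J_q$ is nonempty, since otherwise $\Psi_q$ would be closed off by a forbidden chord or by a repeated edge. A chord at $x_{i_q}$ separates $\Psi_q$ from $\Psi_{q+1}$, so $\max J_q\le\min J_{q+1}$. Since no vertex has two corners in $\Psi_q$, the set $J_q$ avoids the interval $(h(i_{q-1}),h(i_q)]$.

Starting from $\min J_1>0$, induction gives $\min J_q>h(i_q)$ for every $q$. For $q=s$ this says $\min J_s>\ell$, a contradiction. ∎

Let edges $e,f$ cross at $o$. Choose an end $a$ of $f$ and an end $b$ of $e$. The half-edges $oa$ and $ob$ bound one of the four quadrants at $o$. A *cap* of this quadrant is a subarc $\gamma$ of a third edge joining a point $x\ne o$ of $oa$ to a point $y\ne o$ of $ob$. We allow $x=a$ and $y=b$.

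By simplicity, $\gamma$ meets $e\cup f$ only at $x$ and $y$. The Jordan curve $\gamma\cup xo\cup oy$ bounds two closed discs. Let $\Omega(\gamma)$ be the one that contains the chosen quadrant near $o$.

**Lemma 5.** *If $\gamma,\gamma'$ are caps of opposite quadrants at $o$, then $\Omega(\gamma)\cap\Omega(\gamma')=\{o\}$.*

*Proof.* The caps meet different halves of $e$, so they belong to different edges. Neither cap contains an end of the other. Therefore the boundary curves $J,J'$ of the two discs meet only at $o$ and in at most one proper crossing.

The open arc $J'\setminus\{o\}$ begins and ends outside $\Omega(\gamma)$. It crosses $J$ an even number of times, and hence not at all. So the connected set $\Omega(\gamma)\setminus\{o\}$ misses $J'$. Near $o$ it lies outside $\Omega(\gamma')$, so it lies entirely outside. ∎

Now let $n\ge4$, and assume Theorem 3 for smaller drawings.

### 3.2. Connected $F$

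Suppose that $F$ is connected but not 2-connected. Some face $\Phi$ has two corners $c^-,c^+$ at the same vertex $c$. They divide its boundary into walks $\alpha,\beta$ from $c^-$ to $c^+$. We choose them so that

$(*)$ the vertex at each interior corner of $\alpha$ has no other corner in $\Phi$.

To achieve this, choose the repeated vertex and its corners with $\alpha$ as short as possible. The interior vertices of $\alpha$ are then distinct and different from $c$. None occurs on $\beta$, because a closed curve through $c$ that runs in $\Phi$ from $c^-$ to $c^+$ separates them from the vertices of $\beta$ other than $c$.

Call a chord of $\Phi$ *transversal* if it joins an interior corner of $\alpha$ to an interior corner of $\beta$. Let $\mathcal K$ be the complex of noncrossing sets of transversal chords.

It suffices to prove that $\mathcal K$ is acyclic for every choice of $(F,\Phi,c^\pm)$ satisfying $(*)$. To see this, let $\tau$ be a noncrossing set of nontransversal chords. Then $F\cup\tau$ has a face with corners $c^\pm$ that again satisfies $(*)$. Its transversal chords are exactly those of $\Phi$ that do not cross $\tau$. Lemma 2 then shows that $X(\Phi)$ is acyclic, and hence so is $L(F)$.

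Number the corners $\alpha_i$ and $\beta_j$ from $c^-$ to $c^+$. Identify the transversal chord $\alpha_i\beta_j$ with $(i,j)\in\mathbb Z^2$, ordered coordinatewise. Two chords cross at most once, so they cross exactly when their corners alternate around $\Phi$. For transversal chords this means that they are incomparable. Thus $\mathcal K$ is the order complex of a subposet of $\mathbb Z^2$.

This poset is nonempty. Otherwise, every maximal plane extension of $F$ would have a face with two corners at $c$, contrary to Theorem A.

**Claim.** *If $e,f\in\mathcal K$ are incomparable, then $\mathcal K_{\ge e\vee f}$ or $\mathcal K_{\le e\wedge f}$ is acyclic. Joins and meets are taken in $\mathbb Z^2$.*

*Proof.* Write $e=(i,j')$ and $f=(i',j)$, where $i<i'$ and $j<j'$. They cross at a point $o$ and cut $\Phi$ into four discs. Let $R^+$ be the one with the corner $c^+$. Put $a=\alpha_{i'}$ and $b=\beta_{j'}$, and let $\kappa$ be the arc $ao\cup ob$ on the boundary of $R^+$. The transversal chords in $R^+$ form $\mathcal K_{\ge e\vee f}$.

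Suppose that this complex is not acyclic. We show that the quadrant of $R^+$ at $o$ has a cap $\gamma$ with $c\in\Omega(\gamma)$.

Choose an inclusion-maximal noncrossing set $\tau$ of nontransversal chords in $R^+$ such that the complex of transversal chords in $R^+$ not crossing $\tau$ is not acyclic. Let $R$ be the component of $R^+\setminus\bigcup\tau$ adjacent to $\kappa$. By maximality and Lemma 2, $X(R)$ is not acyclic.

The boundary of $R$ consists of $\kappa$ and a walk $P$ from $a$ through $c^+$ to $b$. Let $H$ be the connected plane graph traced by $P$. By $(*)$, it omits the vertex at $\alpha_i$. It contains three distinct vertices: $a$, $c$, and the vertex following $c^+$ on $P$. So the induction hypothesis applies to the subdrawing $D'$ induced by $V(H)$.

The arc $\kappa$ cuts a face $\Psi$ of $H$ into $R$ and a second disc $R^*$. Let $E_0$ be the set of edges of $D'$ that are chords of $\Psi$ with both ends at corners of $P$. Let $X_0$ be the complex of noncrossing subsets of $E_0$.

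Work in $D'$. By Lemma 4, the map $G\mapsto E(G)\cap E_0$ sends $\mathcal Q(H)$ to the poset of nonempty simplices of $X_0$. The preimage of the simplices containing a given simplex $A$ is $\mathcal Q(H\cup A)$. By induction and the fibre lemma, $X_0$ is acyclic.

Since $X(R)\subseteq X_0$ and $X(R)$ is not acyclic, some $g\in E_0$ has interior not contained in $R$. We have $g\ne e$, since $e$ has an end outside $H$. We also have $g\ne f$, since after passing $o$ the edge $f$ runs in $R^*$ and ends at a vertex other than $a,b$.

Thus $g$ can meet the interior of $\kappa$ only in proper crossings, and it must enter $R^*$. Let $\gamma$ be the closure of a component of $g\cap R^*$. Both ends of $g$ are corners of $P$, so both ends of $\gamma$ lie on $\kappa$. By simplicity, one lies on $oa$ and the other on $ob$. Hence $\gamma$ is a cap.

The connected region $R$ misses the boundary of $\Omega(\gamma)$ and contains the chosen quadrant near $o$. Therefore $c\in\overline R\subseteq\Omega(\gamma)$.

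Symmetrically, if $\mathcal K_{\le e\wedge f}$ is not acyclic, the opposite quadrant has a cap $\gamma'$ with $c\in\Omega(\gamma')$. By Lemma 5, these cannot both happen. ∎

Let $m_1,\dots,m_r$ be the minimal elements of $\mathcal K$, sorted by first coordinate. Each $\mathcal K_{\le m_i\wedge m_{i+1}}$ is empty. By the Claim, each $\mathcal K_{\ge m_i\vee m_{i+1}}$ is acyclic. The complex $\mathcal K$ is the union of the cones $\mathcal K_{\ge m_i}$, and
$$(\mathcal K_{\ge m_1}\cup\dots\cup\mathcal K_{\ge m_i})\cap\mathcal K_{\ge m_{i+1}}=\mathcal K_{\ge m_i\vee m_{i+1}}.$$
So $\mathcal K$ is acyclic. This proves (a) for connected $F$.

### 3.3. Disconnected $F$

We use downward induction on the number of edges. As in the proof of Theorem A in [11], we distinguish cases by minimum degree.

*Case 1: every degree is at least three.* Choose a face $\Phi$ with disconnected boundary. Since $F$ is not outerplanar, some vertex $w$ is not on that boundary. Extend $F-w$ to a plane subgraph $F_0$ of $D-w$ that is maximal among those disjoint from $\Phi$.

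Then $\Phi$ is a face of $F_0$, so $F_0$ is disconnected. In $D-w$ we have $L(F_0)=X(\Phi)$. This complex is acyclic by induction on $n$, and it is a join factor of $L(F)$.

*Case 2: some vertex $v$ has degree at most two.* Put $F'=F-v$, and let $L'$ be the complex $L(F')$ in the drawing $D-v$. For $A\in L'$, including $A=\emptyset$, define
$$\operatorname{Vis}(A)=\{x\ne v: vx\text{ crosses no edge of }F'\cup A\}.$$
This set can only grow when $A$ shrinks. By Theorem A, it has at least two elements.

For $T\subseteq\operatorname{Vis}(\emptyset)$, let $F_T$ be $F'$ together with $v$ and the edges from $v$ to $T$. Let $C_T$ be the chain complex with basis $\{A\in L':\operatorname{Vis}(A)=T\}$, whose differential is the augmented simplicial boundary with all other terms omitted.

The simplices of $L(F_T)$ are the sets
$$A\cup\{vx:x\in Y\},\qquad T\subseteq\operatorname{Vis}(A),\quad Y\subseteq\operatorname{Vis}(A)\setminus T.$$
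Those with $\operatorname{Vis}(A)\ne T$ span a subcomplex of the augmented chain complex. Filter this subcomplex by $|A|$. The successive quotients are sums of shifted augmented chain complexes of nonempty simplices, so the subcomplex is exact. The quotient by it is $C_T$. Hence
$$L(F_T)\text{ is acyclic}\iff C_T\text{ is exact}.\tag{1}$$

If $|T|\le1$, then $C_T=0$. This settles the case $\deg v\le1$.

If $\deg v=2$, then $F'$ is disconnected, so $L'$ is acyclic by induction on $n$. For $|T|\ge3$, the graph $F_T$ is not 2-connected and has more edges than $F$. So $C_T$ is exact, by (1) and either Section 3.2 or the downward induction.

Filter the augmented chain complex of $L'$ by $|\operatorname{Vis}(A)|$. The part with $|\operatorname{Vis}(A)|\ge3$ is exact, and so is the whole complex. Thus the quotient $\bigoplus_{|T|=2}C_T$ is exact, and so is each summand. By (1), $L(F)$ is acyclic.

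This completes the proof of Theorem 3. ∎

## 4. A plane flow through every vertex

We prove both parts of Theorem 1 together, calling them the *cycle problem* and the *path problem*. In the cycle problem, choose $t$ arbitrarily. Let $V,E$ be the vertex and edge sets of $D$, and put
$$U=V\setminus\{t\},\qquad k=|U|=n-1\ge2.$$
Place $t$ at infinity, so that $D-t$ is drawn in $\mathbb R^2$.

### 4.1. The parameter space

Let $\mathcal P$ be the poset of plane subgraphs, not necessarily spanning, that contain $t$ and are either 2-connected or a single edge. For $\emptyset\ne S\subseteq U$, let $\mathcal P_S$ consist of the members whose vertices lie in $S\cup\{t\}$.

Each $\mathcal P_S$ is acyclic. For $|S|=1$ it is a point. Otherwise, apply the fibre lemma to the inclusion of the subposet of graphs spanning $S\cup\{t\}$. That subposet and all the fibres are acyclic by Theorem 3(b).

Identify each graph with its indicator vector in $\mathbb R^{V\cup E}$, and each chain with its convex hull. This realizes the order complex of $\mathcal P$ as the compact set $Z$ of all $z\in[0,1]^{V\cup E}$ whose level sets
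$$G_\lambda(z)=\{x\in V\cup E:z_x\ge\lambda\},\qquad 0<\lambda\le1,$$
all belong to $\mathcal P$. In particular, the support of every $z\in Z$ is a plane graph.

Let $\Delta$ be the simplex of probability vectors on $U$.

**Lemma 6.** *Let $\Theta:Z\to\Delta$ be continuous, with $\Theta(z)_v=0$ whenever $z_v=0$. Then $\Theta(z)=(1/k,\dots,1/k)$ for some $z$ whose support lies in a plane graph with at least $2n-3$ edges.*

*Proof.* Let $\Delta_S$ be the face of $\Delta$ spanned by $S$, and let $b$ be the barycentre of $\Delta$. The acyclic carrier lemma gives an augmentation-preserving map $\psi$ from simplicial chains of $\Delta$ to simplicial chains of $Z$ that sends $\Delta_S$ into $\mathcal P_S$.

The map $\Theta$ sends $\mathcal P_S$ into $\Delta_S$. So, on $\partial\Delta$, the map $\Theta_\#\psi$ is chain homotopic to the standard inclusion into the singular chains of $\partial\Delta$. It follows that the boundary of $\Theta_\#\psi[\Delta]$ is nonzero in $\widetilde H_{k-2}(\Delta\setminus\{b\})$. Hence $\Theta(z)=b$ for some $z$ in a closed $(k-1)$-simplex of $Z$.

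Let this simplex be the chain $G^0\subsetneq\dots\subsetneq G^{k-1}$. The graph $G^{k-1}$ contains the support of $z$, so it is spanning. Each step of the chain adds an edge lying on a cycle, and so increases the dimension of the cycle space. Thus $G^{k-1}$ has at least $(n-1)+(k-1)=2n-3$ edges. ∎

### 4.2. Covers

Form a digraph with both arcs $vv',v'v$ for all distinct $v,v'\in U$, a loop at each $v\in U$, and an arc $tv$ for each $v\in U$. Each non-loop arc runs along the corresponding edge of $D$. A loop is drawn as a point. In the path problem, add one more arc $a^*$ from $t$ to $u$, which is not drawn.

A *cover* is a set of arcs such that:

* exactly two arcs leave $t$;
* each $v\in U$ has exactly one entering arc and at most one leaving arc;
* in the path problem, $a^*$ is included.

A cover consists of two directed paths from $t$ and some directed cycles, which together partition $U$. The cycles may have length one or two. The last vertices of the two paths are the *ends* of the cover. Our aim is a plane cover without cycles whose ends can be joined by a further edge.

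Let $N$ be the number of covers, and put $\delta=1/(2kN)$. For $z\in Z$, put $G(z)=G_{1/2}(z)$. Let $H(z)$ be the plane graph on the whole vertex set $U$ formed by the edges $e$ of $D-t$ with $z_e\ge\delta/2$. It contains $G(z)-t$.

### 4.3. A centre, demands and rewards

For $G\in\mathcal P$, the graph $G-t$ is connected. Its union $\widehat G\subseteq\mathbb R^2$ with its bounded faces is contractible, and $\widehat G$ grows with $G$. The carrier lemma gives a continuous map $p_0:Z\to\mathbb R^2$ with $p_0(z)\in\widehat{\operatorname{supp}z}$.

The vector $(2z-1)_+$, formed coordinatewise, lies in $Z$, and its support is contained in $G(z)$. So $p(z)=p_0((2z-1)_+)$ is continuous and satisfies
$$p(z)\in\widehat{G(z)}.\tag{2}$$

The *cells* of $H(z)$ are its vertices, open edges and faces. For $q\in\mathbb R^2$, let $W(z,q)$ be the set of vertices in the closure of the cell containing $q$. This set is nonempty.

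For each $v\in U$, the set $O_v=\{(z,q):v\in W(z,q)\}$ is open. Indeed, $H(z')\subseteq H(z)$ for $z'$ near $z$, and any point near $q$ lies in a cell of $H(z)$ whose closure contains the cell of $q$.

Choose a partition of unity $(\pi_v)_{v\in U}$ on $Z$ whose closed supports lie in the open sets $\{z:(z,p(z))\in O_v\}$. By compactness, there is $\rho>0$ such that the closed disc $B(z)$ of radius $\rho$ about $p(z)$ satisfies
$$\pi_v(z)>0\ \Longrightarrow\ v\in W(z,q)\quad\text{for all }q\in B(z).\tag{3}$$
Define continuous *demands*
$$\sigma_v(z)=\pi_v(z)+\frac{1-\pi_v(z)}{k-1}.$$
They satisfy
$$\sum_{v\in U}\sigma_v=2,\qquad \max\Big\{\pi_v,\frac1{k-1}\Big\}\le\sigma_v\le1.\tag{4}$$

Next we reward cycles that surround or pass near $p(z)$. Fix a smooth 1-form $\omega$ on $\mathbb R^2$ with $d\omega=\chi\,dx\wedge dy$, where $\chi$ is positive on the open disc of radius $\rho$ about the origin and zero elsewhere. Let $\omega_z$ be its translate centred at $p(z)$. Give each arc $a$ within $U$, including loops, the *reward*
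$$w_a(z)=\int_a\omega_z+\max\Big\{0,\,1-\frac{\operatorname{dist}(p(z),a)}{\rho}\Big\}.$$
Arcs leaving $t$ have reward zero. All rewards are continuous in $z$.

For a plane directed cycle $C$ in $U$, let $[C]$ be the closed bounded disc that it encloses. If $C$ has length one or two, let $[C]$ be its vertex or its edge. Write $w(C)$ for its total reward.

**(R1)** If $[C]\cap B(z)=\emptyset$, then $w(C)=0$.

This follows from Stokes' theorem.

**(R2)** There is $c_0>0$, independent of $z$, such that some directed cycle $C$ drawn in $G(z)-t$ has $w(C)\ge c_0$.

If $p(z)$ lies on a vertex or edge of $G(z)-t$, the corresponding loop or 2-cycle has reward at least one. Otherwise, by (2), $p(z)$ lies inside a cycle $C$ of $G(z)-t$. Oriented counterclockwise, $C$ has reward at least $\int_{[C]}\chi(q-p(z))\,dq$. As a function of $p(z)\in[C]$, this integral is continuous and positive. Since there are finitely many cycles, (R2) follows.

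### 4.4. The flow

Put $\theta(z)=\min\{1,\,2\min_{v\in U}z_v\}$. For a function $\varphi$ on the arcs, write $\operatorname{in}(v)$ and $\operatorname{out}(v)$ for its sums over the arcs entering and leaving $v$. A loop counts in both.

Let $\Pi(z)$ be the polytope of nonnegative $\varphi$ satisfying
$$
\begin{aligned}
\varphi_a&\le2z_e &&\text{for each arc $a$ drawn along an edge $e$},\\
\operatorname{in}(v)&\le\min\{1,2z_v\}&&\text{for }v\in U,\\
\operatorname{in}(v)-\operatorname{out}(v)&=\theta(z)\,\sigma_v(z)&&\text{for }v\in U,
\end{aligned}
$$
and, in the path problem, $\varphi_{a^*}=\theta(z)$.

This polytope is nonempty. If $\theta=0$, take $\varphi=0$. Otherwise $G_{\theta/2}(z)$ is spanning and 2-connected. By (4), $\sigma$ is a convex combination of indicator vectors of pairs $\{s,s'\}\subseteq U$. For each pair, Menger's theorem gives the following paths in $G_{\theta/2}(z)$.

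* In the cycle problem, there are paths from $t$ to $s$ and to $s'$ that share only $t$.
* In the path problem, there are two disjoint paths from $\{t,u\}$ to $\{s,s'\}$. Prepend $a^*$ to the one starting at $u$, which may be trivial.

Send $\theta$ units along each of the two paths, and take the corresponding convex combination.

Put $\eta=c_0/(4n)$. Let $\varphi(z)$ be the unique maximizer over $\Pi(z)$ of the strictly concave function
$$\sum_a w_a(z)\varphi_a-\eta\sum_a\varphi_a^2.$$
The nonempty polytopes $\Pi(z)$ have a fixed constraint matrix and continuous right-hand sides. By Hoffman's bound [12], they vary continuously in the Hausdorff metric. Since the maximizer is unique, $\varphi(z)$ is continuous. It has two further properties.

**(F1)** Some $v\in U$ has $\operatorname{in}(v)=1$.

Otherwise all inflows, and hence all arc values, are less than one. The vertices and edges of $G(z)$ have capacity at least one. So we can add a small amount of flow along the cycle from (R2). The derivative of the objective in this direction is at least $c_0-2\eta n>0$, a contradiction.

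**(F2)** Every directed cycle $C$ in the support of $\varphi(z)$ satisfies $[C]\cap B(z)\ne\emptyset$.

Such a cycle is plane, because it is drawn in the support of $z$. If $[C]$ missed $B(z)$, then decreasing the flow along $C$ would leave the linear term unchanged, by (R1), and would decrease $\sum_a\varphi_a^2$.

Now apply Lemma 6 to
$$\Theta(z)_v=\frac{\operatorname{in}(v)}{\sum_{v'\in U}\operatorname{in}(v')},$$
computed for $\varphi(z)$. This map is well defined by (F1), and $\Theta(z)_v=0$ when $z_v=0$. We obtain a point $z$ at which all inflows are equal, and a plane graph $G^*\supseteq\operatorname{supp}z$ with at least $2n-3$ edges.

By (F1), all the inflows equal one. Hence $z_v\ge1/2$ for all $v$, so $G(z)$ is spanning and $\theta(z)=1$. Therefore
$$\operatorname{in}(v)=1,\qquad\operatorname{out}(v)=1-\sigma_v\quad(v\in U),\qquad\operatorname{out}(t)=2,\tag{5}$$
and $\varphi_{a^*}=1$ in the path problem.

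## 5. Rounding the flow

Fix this $z$, and drop it from the notation. The graph $H$ is connected, since it contains the connected spanning graph $G(z)-t$.

Split each vertex into a left copy for its leaving arcs and a right copy for its entering arcs. The conditions defining a cover become degree constraints in a bipartite multigraph. Its incidence matrix is totally unimodular [15]. So (5) implies that $\varphi$ is a convex combination of covers:
$$\varphi=\sum_M\mu_M\mathbf 1_M,\qquad \sigma_v=\sum_{M:\ v\text{ is an end of }M}\mu_M.\tag{6}$$

Call a cover *good* if each of its arcs has $\varphi_a\ge\delta$. The drawn arcs of a good cover lie in $G^*$, and those within $U$ lie in $H$. A cover that is not good has $\mu_M<\delta$. So such covers have total weight at most $N\delta=1/(2k)$. By (4) and (6), every vertex of $U$ is an end of some good cover.

For $s,s'\in U$, write $s\sim s'$ if no good cover has $\{s,s'\}$ as its set of ends.

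**Lemma 7.** *The relation $\sim$ is an equivalence relation. Each class $Y$ satisfies $\sum_{v\in Y}\sigma_v\le1+1/(2k)$.*

*Proof.* Reflexivity and symmetry are clear. Transitivity follows from the usual exchange argument for transversal matroids. Let $M$ be a good cover with ends $s,s'$, and let $v\notin\{s,s'\}$. We must find a good cover with ends $\{v,s\}$ or $\{v,s'\}$.

Take a good cover $M'$ with $v$ as an end. Use two left copies of $t$, with $a^*$, if present, always attached to the second. Then $M$ and $M'$ are matchings. Both cover all right vertices and both copies of $t$, and their uncovered left vertices are their respective ends.

The alternating path in $M\triangle M'$ that starts at the left copy of $v$ therefore finishes at the left copy of $s$ or $s'$. Switching $M$ along this path gives the required good cover.

Finally, a good cover has at most one end in $Y$, and any other cover has at most two. The bound follows from (6). ∎

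Let
$$W=\bigcap_{q\in B}W(z,q).$$
By (3), $W$ contains every $v$ with $\pi_v>0$. By (4), $\sum_{v\in W}\sigma_v\ge1$.

The set $W$ induces a connected subgraph of $H$. Indeed, if $B$ misses $H$, then $W$ is the vertex set of a face boundary of the connected graph $H$. If $B$ meets $H$, then $W$ is a single vertex or the pair of ends of an edge.

We claim that some edge $ss'$ of $H$ has $s\in W$ and $s\not\sim s'$. Otherwise $W$ and all its neighbours lie in one class. If $W=U$, this class has total demand two. If $W\ne U$, it contains a vertex outside $W$, so its total demand is at least $1+1/(k-1)$. Both cases contradict Lemma 7.

Choose such an edge $ss'$, and a good cover $M$ with ends $s,s'$.

**The cover $M$ has no directed cycle.** Suppose that $C$ is one. By (F2), there is a point $q\in[C]\cap B$. Since $C$ is drawn in $H$, the set $[C]$ is a closed union of cells of $H$. Thus
$$s\in W\subseteq W(z,q)\subseteq[C].$$
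The ends $s,s'$ are not vertices of $C$. So $C$ has length at least three, and $s$ lies strictly inside it. The edge $ss'$ of $H$ does not meet $C$, so $s'$ also lies inside.

At least one of the two paths of $M$ avoids $a^*$. It is drawn in $G^*$ and runs from $t$, which is outside $C$, to $s$ or $s'$. It shares no vertex with $C$, so it must cross $C$. This is impossible, because $G^*$ is plane.

Hence the two paths of $M$ contain all vertices. In the cycle problem, adding $ss'$ gives a Hamiltonian cycle of $G^*$. In the path problem, adding $ss'$ and deleting $a^*$ gives a Hamiltonian path of $G^*$ from $t$ to $u$. Since $G^*$ is plane and has at least $2n-3$ edges, Theorem 1 follows. ∎
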